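\documentclass[11pt]{article}
\usepackage[margin=30mm]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\db}{\bar\partial}

\begin{document}

\noindent{\Large\bfseries Recovering an analytic surface from a sparse family of geodesics}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\noindent{\em Abstract.} We show that a complete real-analytic surface of pinched negative curvature is determined, up to coverings, by the lengths of the closed geodesics in any non-cyclic subgroup of its fundamental group. The lengths of the simple closed geodesics in any three-holed torus suffice as well. In particular, two closed analytic surfaces of non-constant negative curvature that give the same lengths to the curves of one pair of pants have a common finite cover.

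\section{Introduction}

Birman and Series \cite{BS} proved that the simple geodesics of a closed hyperbolic surface visit very little of it: their union is nowhere dense. Buser and Parlier \cite{BP} gave explicit lower bounds for the radii of disks which they all miss. A small change of the metric inside such a disk leaves the length of every simple closed geodesic as it was. So the theorem of Otal \cite{Otal} and Croke \cite{Croke}, that the marked lengths of all closed geodesics determine a closed negatively curved surface, fails for simple geodesics. It fails for the same reason for the geodesics of a proper subsurface.

Various smaller families are known to determine a smooth metric. Examples are families whose complement grows subexponentially (Sawyer), homology classes (Gogolev and Rodriguez Hertz) and subgroups with full limit set (Hao); see \cite{CR,Ca2} for these results and their extensions. Cantrell \cite{Ca} constructed examples of arbitrarily slow growth. By the argument above, each of these families has to be dense in the surface.

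For real-analytic metrics the argument disappears, and it is natural to ask whether a family that leaves gaps can still determine the metric inside them. This is not a direct matter of analytic continuation, because the lengths do not visibly give the metric near any point. The closest result we know is due to De Simoi, Kaloshin and Leguil \cite{DKL}. They recover an analytic open dispersing billiard from its periodic orbits, assuming two symmetries and a genericity condition.

In this article we answer the question for surfaces, with no assumption of symmetry, genericity or closeness of the metrics. Call an oriented surface {\it admissible} if it carries a complete real-analytic metric whose curvature lies between two negative constants.

\begin{theorem}\label{thm:group}
Let a non-cyclic group $\Gamma$ act freely and properly discontinuously, by orientation preserving isometries, on simply connected admissible surfaces $M$ and $M'$. If each element of $\Gamma$ has the same translation length in $M$ and $M'$, then there is a $\Gamma$-equivariant isometry $M\to M'$.
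\end{theorem}

Thus an admissible surface with non-cyclic fundamental group is determined by its marked length spectrum, funnels included. One may also take for $\Gamma$ any non-cyclic subgroup of a closed surface group, however small its limit set. For simple geodesics we obtain the following.

\begin{theorem}\label{thm:simple}
Let a three-holed torus $Y$ be embedded $\pi_1$-injectively in admissible surfaces $S$ and $S'$. If each simple closed curve of $Y$ has the same geodesic length in $S$ and $S'$, then there is a $\pi_1(Y)$-equivariant isometry between the universal covers.
\end{theorem}

\begin{corollary}\label{cor:closed}
Let $S$ and $S'$ be closed admissible surfaces, $S$ of non-constant curvature. Suppose that they give the same lengths to the elements of a common non-cyclic subgroup, or to the simple closed curves of a common $\pi_1$-injective three-holed torus. Then they have a common finite Riemannian cover.
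\end{corollary}

The conclusion cannot be improved to an isometry, as the subsurface may lift to a finite cover. Constant curvature has to be excluded, as hyperbolic structures can be deformed outside a subsurface.

Both theorems follow from a statement about a three-parameter family of curves. We say that two geodesics of $M$ are {\it apart} if they are disjoint and have no common endpoint. The {\it position} of two oriented geodesics that are apart records on which side of each the other one lies.

\begin{theorem}\label{thm:main}
Let $a_1,a_2,a_3,w$ be orientation preserving isometries of a simply connected admissible surface $M$. Assume that $a_i$ is hyperbolic with oriented axis $\alpha_i$, put $\alpha_4=w\alpha_1$, and assume that $\alpha_i$ and $\alpha_{i+1}$ are apart for $i=1,2,3$. Let $M',a_i',w'$ be a second such system, in which these three pairs of axes have the same positions. Suppose that
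\[
a_1^{n_1}a_2^{n_2}a_3^{n_3}w\quad\text{and}\quad a_1'^{\,n_1}a_2'^{\,n_2}a_3'^{\,n_3}w'
\]
have the same translation length whenever $|n_1|,|n_2|,|n_3|$ are all large. Then an isometry $M\to M'$ conjugates $a_i$ to $a_i'$ and $w$ to $w'$.
\end{theorem}

The proof builds on several earlier ideas. We read a normal form off the lengths of orbits that wind many times around a periodic orbit, as is done in \cite{DKL}. We work in the transport twistor space of Bohr and Paternain \cite{BoP}, and collapse its boundary to the space of geodesics in the manner of LeBrun and Mason \cite{LM} and of Bohr, Monard and Paternain \cite{BMP}. The last three authors have also proved rigidity for globally defined biholomorphisms of such spaces \cite{BMP2}. Our holomorphic curves are complex solutions of the eikonal equation on the dark side of a caustic, which were studied by Magnanini and Talenti \cite{MT}. The two main steps here are to continue these curves until they cover the surface, and to deduce from two families of them that a local conjugacy of geodesic flows comes from a map of points.

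\medskip
\noindent{\bf Organization.} Section 2 sets up the complex geometry and describes the proof. Section 3 constructs the curves. Section 4 turns equal lengths into a map between spaces of geodesics. Section 5 shows that this map is an isometry and deduces the theorems. Two facts of complex analysis are proved in an appendix.

\section{Complex directions}

Throughout, $M$ is a simply connected admissible surface, of curvature $-k_2^2\le K\le -k_1^2<0$.

\subsection{The twistor space}

On the unit tangent bundle $UM$, let $\eta_1,\eta_2$ measure the motion of the foot point of $v$ along $v$ and $iv$, and let $\omega$ be the connection form. Then
\[
d\eta_1=\omega\wedge\eta_2,\qquad d\eta_2=-\omega\wedge\eta_1,\qquad d\omega=-K\eta_1\wedge\eta_2 .
\]
We think of a point $(v,\psi)$ of $N=UM\times\R$ as the vector $v$ rotated through the imaginary angle $i\psi$. Put
\[
\lambda=\cosh\psi\,\eta_1+i\sinh\psi\,\eta_2,\qquad
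\vartheta_1=\omega+i\,d\psi,\qquad
\vartheta_2=\sinh\psi\,\eta_1+i\cosh\psi\,\eta_2 .
\]
The form $\Omega=d\lambda=-i\,\vartheta_1\wedge\vartheta_2$ is closed, and $\Omega\wedge\bar\Omega\neq0$ for $\psi\ne0$. So $\{\psi\neq0\}$ is a complex surface on which $\vartheta_1,\vartheta_2$ span the $(1,0)$-forms and $\Omega$ is a holomorphic symplectic form. With $dd^c$ normalized to give the Laplacian on $\C$, we have
\begin{equation}\label{eq:levi}
d^c\psi=-\omega,\qquad dd^c\psi=K\,\eta_1\wedge\eta_2 .
\end{equation}

The map $(v,\psi)\mapsto\mu=e^{-\psi}v$ identifies $\{\psi>0\}$ with the open unit disk bundle $Z$ minus its zero section $Z_0$. Write the metric as $n^2|dz|^2$ and regard $\mu$ as a number in the unit disk. Then
\begin{equation}\label{eq:coord}
\lambda=\tfrac n2(\mu^{-1}dz+\mu\,d\bar z),
\end{equation}
and the $(1,0)$-forms are spanned by $dz-\mu^2d\bar z$ and $d\mu+i\mu\,{*d}\log n$. Hence the complex structure extends to $Z$, and $Z_0$ and the fibers are complex curves.

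\subsection{Collapsing the boundary}\label{sec:collapse}

Let $\G$ be the annulus of oriented geodesics $g$ of $M$, with endpoints $g^\pm$. Its tangent vectors are normal Jacobi fields, and $d\eta_1$ descends to an area form on it, again denoted by $\Omega$. For $v\in UM$ let $[v]$ be the geodesic it generates. Let $J_v$ be the Jacobi field that vanishes at the foot point of $v$ with derivative $iv$. The geodesics through a point $x$ form a circle $U_x\subset\G$.

The map $\theta\mapsto[e^{i\theta}v]$ is analytic. For small $|\psi|$ it therefore has a value $\Pi(v,\psi)$ at $\theta=i\psi$, in a complexification $\G^\C$ of $\G$. If $X_1,X_2,V$ is the frame dual to $\eta_1,\eta_2,\omega$, the coordinates of $\Pi$ are annihilated by $\partial_\psi-iV$ and $\cosh\psi\,X_1+i\sinh\psi\,X_2$. These fields span the common kernel of $\vartheta_1,\vartheta_2$, so $\Pi$ is holomorphic for $\psi\neq0$. By analytic continuation, $\Pi^*\Omega=\Omega$.

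In complexified real coordinates $\mathbf p$, the {\it real blow-up} of $\G^\C$ along $\G$ is the set of pairs $(\mathbf p,L)$ where $L\subset\R^2$ is a line containing $\im\mathbf p$.

\begin{lemma}\label{lem:blow}
Near any compact subset of $\{\psi=0\}$, the map $\Pi$ lifts to an analytic open embedding of $N$ in the real blow-up, sending $(v,0)$ to $([v],\R J_v)$.
\end{lemma}

\begin{proof}
We have $\im\Pi=\psi J_v+O(\psi^3)$, so the lift is analytic. A non-trivial Jacobi field has at most one zero, and this zero is simple. Hence $v\mapsto([v],\R J_v)$ is an injective local diffeomorphism, and the inverse function theorem applies.
\end{proof}

In particular, take an analytic immersed arc in $\G$ each of whose tangent Jacobi fields has a zero. Its complexification lifts analytically to $N$, and the lift varies continuously or analytically when the complexified arc does.

Over a large open disk of $M$ we now glue, by means of $\Pi$, the space $Z$ and its mirror image $\{-\infty\le\psi<0\}$ to a thin neighborhood of $\G$ in $\G^\C$. By Lemma~\ref{lem:blow} the result is a complex surface $W$. It depends on the disk, which we always take large enough for the compact sets under discussion. Points of $\G$ are called {\it real}. The surface $W$ has an antiholomorphic involution $\psi\mapsto-\psi$. It also has a holomorphic involution $\iota:v\mapsto-v$, which fixes only the two zero sections. The two disks over a point $x$ join along $U_x$ to form a smooth rational curve $D_x$.

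We often use that isolated intersections of complex curves have positive multiplicity, at least two at a tangency, and that total multiplicities are stable under perturbation.

\subsection{Scheme of proof}

The lengths in Theorem~\ref{thm:main} give a correspondence between geodesics of $M$ and $M'$, defined near the axes $\alpha_i$ and near geodesics joining them. Close to an axis $\alpha$, the level sets of the normal form are holomorphic curves in $W$ lying over thin convex neighborhoods of $\alpha$. We show that they belong to an analytic family whose convex sets exhaust $M$. The correspondence continues along this family, and three axes suffice to extend it to a diffeomorphism $\Phi:\G\to\G'$.

It remains to show that $\Phi$ preserves concurrence. The curves of one family sweep out a real hypersurface of $Z$, near which $\Phi$ is holomorphic. Six such hypersurfaces cut the fibers of $Z$ into sectors, and an argument of Hartogs type fills these in. So $\Phi(U_x)$ bounds a holomorphic disk. Counting intersections shows that this disk is a fiber.

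\section{Convex bands around an axis}

Fix an orientation preserving hyperbolic isometry $a$, with oriented axis $\alpha$ and translation length $\ell$. We write $\bar\alpha$ for $\alpha$ with the reverse orientation. Two oriented geodesics that are apart are {\it opposed} if each lies on the left of the other or each lies on the right of the other. Otherwise they are {\it parallel}. Let $\G_\alpha$ be the set of geodesics parallel to $\alpha$.

\subsection{Bands and their properties}\label{sec:bands}

Write $\zeta=s+it$. A {\it band} is a real-analytic map $f=(v,\psi):\C\to N$, with foot point $x(\zeta)$, such that for some $T>0$:
\begin{enumerate}
\item $f^*\vartheta_1$ and $f^*\vartheta_2$ are multiples of $d\zeta$;
\item $f(\zeta+1)=af(\zeta)$ and $f(\zeta+2iT)=f(\zeta)$, while $v$ is even and $\psi$ is odd in $t$;
\item $\psi>0$ for $0<t<T$, the vector $x_s$ never vanishes, and $\eta_1(\partial_s)>0$ for $t=0,T$.
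\end{enumerate}

By 1, the Jacobian of $x$ is $|\vartheta_2(\partial_s)|^2/(\sinh\psi\cosh\psi)$, which is positive for $0<t<T$. There $\psi$ is superharmonic by \eqref{eq:levi}. So Hopf's lemma gives $\psi_t>0$ at $t=0$ and $\psi_t<0$ at $t=T$. Consequently, condition 3 is $C^1$-open among maps satisfying 1 and 2.

On the two boundary lines, condition 1 gives $x_s=|x_s|v$ and $\omega(\partial_s)=\psi_t$. Their images thus have geodesic curvature $\psi_t/|x_s|$, and bend towards the image of the strip. Near $t=0$ the map $x$ is a local diffeomorphism in the variables $(s,t^2)$, and similarly near $t=T$. In the induced metric the closed strip is complete with convex boundary, so any two of its points are joined by a geodesic.

It follows that $x$ maps the strip homeomorphically onto a strictly convex $a$-invariant set $A$. This set contains $\alpha$ in its interior. We call its two boundary curves {\it caustics}. Their tangent geodesics lie in $\G_\alpha$. We regard $\psi$, $\mu$ and $\zeta$ as functions on $A$.

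As $f^*\Omega=0$, the form $f^*\lambda$ has a primitive $\phi=r+ib$, where
\[
dr=\cosh\psi\,\eta_1,\qquad db=\sinh\psi\,\eta_2 .
\]
It is a local diffeomorphism inside $A$ and maps each caustic isometrically to a horizontal line. So, after adding a constant, $\phi$ is a homeomorphism of $A$ onto $\R\times[0,B]$, with $b=0$ on the right caustic. Moreover $\phi\circ a=\phi+P$, where the {\it perimeter} $P>\ell$ is the length of either caustic modulo $a$. The conformal structure defined by $\zeta$ is that of
\begin{equation}\label{eq:conf}
|\vartheta_2|^2=\tanh^2\psi\,dr^2+\coth^2\psi\,db^2 ,
\end{equation}
and the map $\zeta\mapsto x$ has dilatation $\coth\psi$.

\subsection{Thin bands}\label{sec:thin}

The geodesic $\alpha$ is a saddle of the analytic area preserving map $a$ of $\G$. By Moser's theorem \cite{Moser} there are analytic coordinates $(p,q)$ centered at $\alpha$ in which
\[
\Omega=dq\wedge dp,\qquad a(p,q)=(e^{\Lambda}p,e^{-\Lambda}q),
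\]
where $\Lambda>0$ is an analytic function of $I=pq$. Iterating $a$ extends these {\it Moser coordinates} along the curves $\{p=0\}=\{g^-=\alpha^-\}$ and $\{q=0\}=\{g^+=\alpha^+\}$. Jacobi fields tangent to these curves are bounded in one direction, and so have no zeros. We choose signs so that $\partial_p$ and $\partial_q$ point to the right of $\alpha$. Locally, $\G_\alpha=\{I>0\}$.

For small $I>0$ consider the curve
\[
\zeta\mapsto\sqrt I\,(e^{\Lambda\zeta},e^{-\Lambda\zeta})\in\G^\C .
\]
Its imaginary part is $\sqrt I\sin(\Lambda t)\,(e^{\Lambda s},-e^{-\Lambda s})$. So it lifts to the real blow-up, analytically in $(\sqrt I,\zeta)$ up to and including $I=0$. At $I=0$, the Jacobi field $e^{\Lambda s}\partial_p-e^{-\Lambda s}\partial_q$ is a positive multiple of $J_v$ for a vector $v$ that moves along $\alpha$ with positive speed as $s$ increases. By Lemma~\ref{lem:blow}, the curve is therefore a band for small $I>0$. We call these bands {\it thin}. They shrink to $\alpha$ as $I\to0$, and by Stokes' theorem
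\begin{equation}\label{eq:thin}
T=\pi/\Lambda(I),\qquad P=P(I)=\ell+\int_0^I\Lambda .
\end{equation}

\subsection{Estimating the shape of a band}

Fix $P_0>\ell$. In this subsection, constants are uniform over all bands with $P\ge P_0$. Put $u=\psi-\tanh\psi$ and $m=\min(b,B-b)$.

\begin{lemma}\label{lem:grad}
We have $B\asymp P$ and $e^u-1\asymp m$. In particular $|\nabla b|=\sinh\psi\asymp m^{1/3}+m$.
\end{lemma}

\begin{proof}
By \eqref{eq:conf}, equation \eqref{eq:levi} reads
\[
u_{bb}+(\coth^4\psi\;u_r)_r=K\,H(u),\qquad H(u)=\frac1{\sinh\psi\cosh\psi}.
\]
The function $H$ is strictly decreasing, and $H(u)\ge\frac12e^{-2u}$.

Define $\psi_+(b)$ by $\sinh\psi_+-\arctan\sinh\psi_+=k_2b$. Then $u_+=\psi_+-\tanh\psi_+$ satisfies $u_+''=-k_2^2H(u_+)$. At a positive maximum of $u-u_+$ we would have $KH(u)\le u_+''<-k_2^2H(u)$, which is impossible. So $u\le u_+(b)$, and likewise $u\le u_+(B-b)$. This gives $e^u-1\le Cm$.

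Integrating $dr$ along $\alpha$ gives $P\le\ell\max\cosh\psi$. Hence $B\ge B_0>0$ and $P\le CB$.

Next let $u_-=\log(1+\varepsilon b(B-b)/B)$. Then $u_-''\ge-(2\varepsilon/B+2\varepsilon^2)e^{-2u_-}$. Choose $\varepsilon$ with $2\varepsilon/B_0+2\varepsilon^2\le k_1^2/2$. At a negative minimum of $u-u_-$ we would have $u_-''\le KH(u)<-\frac12k_1^2e^{-2u_-}$, again impossible. So $e^u-1\ge\varepsilon m/2$.

Finally, the curve $b=B/2$ has length $\int dr/\cosh\psi\le CP/B$ modulo $a$. This length is at least $\ell$, so $B\le CP$.
\end{proof}

By the Ahlfors--Schwarz lemma in Yau's form \cite{Yau}, the metric of $M$ is conformal and bi-Lipschitz to a complete hyperbolic metric. Choose a conformal coordinate $z$ on $M$ in which $M=\{|y|<\pi/2\}$, where $y=\im z$, and $a$ is the translation by some $\ell_0>0$. The hyperbolic metric is $|dz|/\cos y$.

\begin{lemma}\label{lem:round}
On $A$ we have $e^\psi\asymp P\cos y$. The interior of $A$ contains $\{P\cos y\ge C\}$.
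\end{lemma}

\begin{proof}
Extend $b$ to $M$ by the constants $0$ and $B$. Let $\mathcal M$ denote averaging over hyperbolic disks of radius 1. We claim that
\[
|\mathcal Mb-b|\le C .
\]
If the disk lies in $A$, then $\db\phi$ is bounded by \eqref{eq:coord}, so $\phi$ differs from a holomorphic function by a bounded amount. Otherwise $m$ vanishes somewhere in the disk. Since $\log(1+m)$ is Lipschitz by Lemma~\ref{lem:grad}, both $m$ and $|\nabla b|$ are then bounded on the disk. The claim follows in either case.

Let $\delta=\min(1,1/B,\min_A\cos y)$ and $E=b-\frac B\pi(y+\frac\pi2)$. Then $|\mathcal ME-E|\le C$, and $|E|\le1$ where $\cos y\le\delta$. The function $\log\cos y$ is 1-Lipschitz and has Laplacian $-1$ in the hyperbolic metric. So for large $C_1$, averaging strictly increases the periodic functions $\pm E-C_1\log(\cos y/\delta)$. Their maxima over $\{\cos y\ge\delta/e\}$ are therefore attained where $\cos y\le\delta$. Thus
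\begin{equation}\label{eq:E}
|E|\le C\big(1+\log(\cos y/\delta)\big)\qquad\text{for }\cos y\ge\delta .
\end{equation}

We show that $B\delta$ is bounded below. If $B$ is bounded, then so is $P$. Then $a$ moves the points of the caustics a bounded distance, so they stay near $\alpha$. We may thus assume that $B$ is large and $\delta<1/B$, and that $\cos y=\delta$ at a point of, say, the right caustic with $y<0$. Start next to this point and follow the gradient of $b$ for a length $D\geq1$. Lemma~\ref{lem:grad} shows that $b$ reaches $\min(ce^{cD},B/2)$, while $y+\frac\pi2\le C\delta e^{CD}$. By \eqref{eq:E},
\[
\min(ce^{cD},B/2)\le CB\delta e^{CD}+C(1+D).
\]
Fixing a large $D$ gives the lower bound.

Hence $B\cos y\ge c$ on $A$, and $|E|\le C(1+\log^+(B\cos y))$ everywhere. It follows that $1+m\asymp B\cos y$ on $A$, and that $m>0$ where $B\cos y$ is large. Lemma~\ref{lem:grad} finishes the proof.
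\end{proof}

Lemma~\ref{lem:round} holds trivially for thin bands as well.

\subsection{Continuing the family}

\begin{proposition}\label{prop:family}
The thin bands extend to a family of bands $f_P$ of perimeter $P\in(\ell,\infty)$, each defined up to translation of $s$, with the following properties.
\begin{enumerate}
\item $T(P)$ is analytic. Locally in $P$, the translations can be chosen so that the map $\Psi(\zeta,P)\in W$ given by $f_P(\zeta)$ extends holomorphically to complex $P$, with $\Psi^*\Omega=dP\wedge d\zeta$.
\item The convex sets $A_P$ increase strictly from $\alpha$ to $M$. Each geodesic of $\G_\alpha$ is tangent to exactly one caustic, at one point.
\item The curves $C_P=\Psi(\C,P)$ are pairwise disjoint.
\end{enumerate}
\end{proposition}

\begin{proof}
{\it Every band lies in a local family.} Perform the gluing of Section~\ref{sec:collapse} modulo $a$ near the band, using the surface $\G_\alpha/a$ as real part. The band becomes an embedded elliptic curve in a complex surface with a holomorphic symplectic form. By Lemma~\ref{lem:elliptic}, it is a fiber of a holomorphic function $P$ with $\Omega=dP\wedge d\zeta$. Normalize $P$ to equal the perimeter on the given band. By uniqueness, $P$ commutes with conjugation.

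Define $\Psi$ by flowing along $\partial_\zeta$ from the complexification of a real transversal. For real $P$ the period lattice is invariant under conjugation, so by continuity it is spanned by $1$ and $2iT(P)$ with $T(P)$ real. These fibers lift to $N$ by Lemma~\ref{lem:blow}. They are bands because condition 3 is open, and they have perimeter $P$ by Stokes' theorem. Any nearby band is one of them, as $P$ is constant on compact curves.

{\it Limits of bands are bands.} Let $f_j$ be bands with $P_j\to P_*\in(\ell,\infty)$. By Lemma~\ref{lem:grad}, $B$ stays in a compact subset of $(0,\infty)$ and $\psi\asymp m^{1/3}$. Put $\varrho=\int_0^bm^{-2/3}db$. Then \eqref{eq:conf} is comparable to $m^{2/3}(dr^2+d\varrho^2)$, and the metric of $M$ is at most $C(dr^2+d\varrho^2)$.

So $\zeta\mapsto(r,\varrho)$ is a uniformly quasiconformal map of flat cylinders. Hence $T_j$ stays in a compact subset of $(0,\infty)$, and these maps and their inverses are equicontinuous up to the boundary. It follows that the foot point maps $x_j$ are equicontinuous, and that $\psi_j\ge c$ on the line $t=T_j/2$. By superharmonicity,
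\begin{equation}\label{eq:lower}
\psi_j\ge c\min(t,T_j-t).
\end{equation}

Translate $s$ so that $x_j(0)$ is bounded, which Lemma~\ref{lem:round} allows. On bounded sets the $f_j$ give holomorphic maps into a compact part of $W$, and these form a normal family. Otherwise the rescaling lemma of Zalcman and Brody \cite{Brody} would give a non-constant entire curve. By equicontinuity it would lie in a single $D_x$, with $|\psi|$ bounded, contradicting Liouville's theorem.

Pass to a limit. On the boundary lines, the derivative of the $j$-th map is $(\psi_j)_tJ_{v_j}$. By \eqref{eq:lower} the limit is an immersion there, tangent to Jacobi fields with zeros. So by Lemma~\ref{lem:blow} the $f_j$ converge smoothly to a map $f$ satisfying conditions 1 and 2, with $\psi>0$ in the open strip.

For any band, condition 1 gives $b_t=\tanh\psi\sinh\psi\,\eta_1(\partial_s)$. Hence $u/m$ tends to $|\psi_t|/|x_s|$ at the boundary. By Lemma~\ref{lem:grad} and \eqref{eq:lower}, $|(x_j)_s|\ge c$ there. If $x_s$ vanished at an interior point, then $f$ would meet a fiber with multiplicity at least two; it is not contained in a fiber, by periodicity. The same would hold for $f_j$, which is a graph over the interior of its convex set. Thus $f$ is a band. Together, the two steps give the family and property 1.

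{\it Monotonicity.} Along a geodesic tangent to a caustic, the Jacobi fields $\partial_s\Psi$ and $\partial_P\Psi$ are independent. The first vanishes at the point of tangency, so the second does not. Each caustic therefore moves with non-zero normal velocity. It moves outwards, since it is convex and its length increases. With Lemma~\ref{lem:round}, this proves property 2.

Finally, fix $P$. For $Q>P$, the curves $C_P$ and $C_Q$ have no real point in common, by property 2. They are compact modulo $a$. So the set of $Q>P$ for which they meet is closed, and it is open by stability of intersections. It contains no $Q$ close to $P$, so it is empty.
\end{proof}

Let $\mu_P$ be the section of $Z$ defined by $f_P$ over the interior of $A_P$, and let $\Sigma_\alpha$ be the union of the graphs of all $\mu_P$. By Proposition~\ref{prop:family} and Lemma~\ref{lem:round}, this is a properly embedded real hypersurface of $Z\setminus Z_0$. Let $e_\alpha$ be the continuous unit vector field tangent to $\alpha$ and to the caustics. Then $\Sigma_\alpha$ meets the fiber over $x$ in a simple arc $R_\alpha(x)$ joining $0$ to $e_\alpha(x)$. This arc depends continuously on $x$.

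\begin{lemma}[Wide bands]\label{lem:wide}
As $P\to\infty$ we have $T\to\pi/\ell_0$. For suitable real $s_P$, the foot point of $f_P(\zeta+s_P)$ tends to $z=\ell_0\zeta-i\pi/2$, locally uniformly in the open strip. On compact subsets of $M$ we have $P\mu_P\to n\ell_0/2$, and $\mu_P(x)$ is a Lipschitz function of $(x,1/P)$ for large $P$.
\end{lemma}

\begin{proof}
The line $y=0$ separates the caustics, and $\psi\ge\log P-C$ on it. By superharmonicity,
\[
\psi\ge(\log P-C)\min(t,T-t)/T .
\]
So the dilatation of $\zeta\mapsto z$ tends to 1 on $\{\varepsilon T\le t\le(1-\varepsilon)T\}$. By Lemma~\ref{lem:round} it also tends to 1 on $\{\cos y\ge\varepsilon\}$. Comparing moduli of cylinders in both directions gives $T\to\pi/\ell_0$. After translation, any limit of these quasiconformal maps induces a holomorphic homotopy equivalence between cylinders of the same modulus, and so has the stated form.

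Since $f_P$ is holomorphic into $Z$ and $\mu_P\to0$, the convergence is smooth. Pulling back $\Omega=d\lambda$ by $(x,P)\mapsto\mu_P(x)$ and using \eqref{eq:coord}, we get
\[
\partial_P(1/\mu_P)=2\zeta_z/n\longrightarrow 2/(n\ell_0),
\]
locally in $C^1$. The remaining assertions follow by integration.
\end{proof}

\section{From lengths to a map of geodesics}

From here on we assume the hypotheses of Theorem~\ref{thm:main}. Primes denote objects belonging to $M'$.

\subsection{What the lengths determine}

Choose Moser coordinates for $\alpha_1,\alpha_2,\alpha_3$, and transport the first by $w$ to $\alpha_4$. For each reversed axis start with the coordinates $(-q,-p)\circ\iota$. Do the same in $M'$. For each oriented axis we may still make a change of the form
\begin{equation}\label{eq:gauge}
(p,q)\mapsto(e^{-\dot\varphi(I)}p,\,e^{\dot\varphi(I)}q),
\end{equation}
where $\dot\varphi$ is the derivative of an analytic function $\varphi$. Let $\Phi_\alpha$ be the local map from $\G$ to $\G'$ that is the identity in the coordinates of $\alpha$ and $\alpha'$.

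\begin{lemma}\label{lem:lengths}
Corresponding axes have the same $\ell$ and $\Lambda$. After changes \eqref{eq:gauge}, the following holds for $i=1,2,3$. If $\alpha\in\{\alpha_i,\bar\alpha_i\}$ and $\beta\in\{\alpha_{i+1},\bar\alpha_{i+1}\}$, then $\Phi_\alpha=\Phi_\beta$ near the geodesic from $\alpha^-$ to $\beta^+$.
\end{lemma}

\begin{proof}
{\it A formula for the lengths.} Take all $n_i>0$; the other signs amount to reversing axes. At the geodesic from $\alpha_i^-$ to $\alpha_{i+1}^+$ we have $p_i=q_{i+1}=0$. The numbers $q_i$ and $p_{i+1}$ are non-zero there, with signs given by the position of the axes. Since stable and unstable Jacobi fields are independent, $(I_i,I_{i+1})$ are local coordinates near this geodesic. Write $g_i$ for the geodesic with these coordinates.

Over a Moser chart we have $\eta_1=d\tau+\frac12(q\,dp-p\,dq)$ for an analytic function $\tau$ on $UM$. Put $\xi=\frac12\log|p/q|$ and $\sigma=\tau+I\xi$. Then
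\[
\eta_1=d\sigma-\xi\,dI,\qquad \sigma\circ a=\sigma+P(I).
\]
So $\sigma_i-\sigma_{i+1}$ is constant along $g_i$, with differential $\xi_i\,dI_i-\xi_{i+1}\,dI_{i+1}$. Hence
\[
\sigma_i-\sigma_{i+1}=\tfrac12\sum_{j=i,i+1}(I_j\log|I_j|-I_j)+G_i(I_i,I_{i+1}),
\]
where $G_i$ is analytic and
\begin{equation}\label{eq:G}
dG_i=-\log|q_i|\,dI_i-\log|p_{i+1}|\,dI_{i+1}.
\end{equation}

Set $I_4=I_1$, $g_0=w^{-1}g_3$ and $G=G_1+G_2+G_3$. Give $I_i$ the sign of $p_i(g_{i-1})q_i(g_i)$. The three conditions $g_{i-1}=a_i^{n_i}g_i$ then become
\begin{equation}\label{eq:crit}
\log|I_i|+n_i\Lambda_i(I_i)+\partial_iG=0 .
\end{equation}
For large $n_i$, the contraction principle in the variables $\log|I_i|+n_i\Lambda_i(0)$ gives a solution with
\begin{equation}\label{eq:I}
|I_i|=(1+o(1))\,e^{-n_i\Lambda_i(0)-\partial_iG(0)} .
\end{equation}
For this solution, $g_0$ is the axis of $a_1^{n_1}a_2^{n_2}a_3^{n_3}w$. Adding up the changes of $\sigma$, we find that the translation length is
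\begin{equation}\label{eq:L}
L=\sum_i\big(n_iP_i(I_i)+I_i\log|I_i|-I_i\big)+G(I_1,I_2,I_3).
\end{equation}
By \eqref{eq:thin}, equations \eqref{eq:crit} say that the right hand side is at a critical point.

{\it Reading off the data.} Substituting \eqref{eq:crit} in \eqref{eq:L} gives
\[
L=\sum n_i\ell_i+G(0)-\sum I_i+O\Big(\sum n_iI_i^2\Big).
\]
Let two of the $n_i$ tend to infinity, and then the third. This shows that the lengths determine $\ell_i$, $G(0)$, $\Lambda_i(0)$ and $\partial_iG(0)$.

Let $\delta P_i$ and $\delta G$ be the differences between the data of $M'$ and of $M$, and interpolate linearly between the two. The derivative of the critical value \eqref{eq:L} along the interpolation is $\sum n_i\,\delta P_i(I_i)+\delta G$, evaluated at a point that satisfies \eqref{eq:I} uniformly. Take $n_i=\lfloor\rho_i k\rfloor$ with $k\to\infty$, where the positive numbers $\rho_i\Lambda_i(0)$ are rationally independent. Distinct monomials in the $I_i$ then decay at distinct exponential rates, and the coefficient of each is an affine function of a single $n_i$. Unless all $\delta P_i$ and $\delta G$ vanish, one term dominates and the derivative has a constant sign. This would contradict the equality of lengths.

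{\it Adjusting the coordinates.} Let $J_i$ denote a value of $I_i$ together with an orientation of $\alpha_i$. We have shown that
\[
\delta G_1(J_1,J_2)+\delta G_2(J_2,J_3)+\delta G_3(J_3,J_1)=0 .
\]
Fix $J_3^0$, and put $\varphi_1=-\delta G_3(J_3^0,\cdot)$ and $\varphi_2=\delta G_2(\cdot,J_3^0)$. Then $\delta G_1=\varphi_1-\varphi_2$. The function $\varphi_3=\varphi_2-\delta G_2=\varphi_1+\delta G_3$ depends on $J_3$ only. So $\delta G_i=\varphi_i-\varphi_{i+1}$ cyclically. By \eqref{eq:G}, the corresponding changes \eqref{eq:gauge} in $M'$ make $dG_i'=dG_i$. Then $q_i$ and $p_{i+1}$ are the same functions of $(I_i,I_{i+1})$ in both surfaces, which is the assertion.
\end{proof}

We now extend $\Phi_\alpha$. By \eqref{eq:thin} and analyticity, $T(P)=T'(P)$ for all $P$. Take $\beta$ as in the lemma. Along the caustic on the side of $\beta$, the forward endpoint of the tangent moves monotonically from $\alpha^-$ to $\alpha^+$. So exactly one tangent lies on the analytic curve $\{g^+=\beta^+\}$. The intersection is transverse, since only one of the two tangent Jacobi fields has a zero. Putting $s=0$ there makes $\Psi$ analytic for all $P$. We normalize $\Psi'$ in the same way.

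By Lemma~\ref{lem:lengths}, $\Phi_\alpha$ respects these normalizations on thin bands. So
\[
\Phi_\alpha=\Psi'\circ\Psi^{-1}
\]
extends the map given near $\alpha$. It is an analytic area preserving diffeomorphism $\G_\alpha\to\G'_{\alpha'}$ that conjugates $a$ to $a'$ and preserves $P$. It is also defined and holomorphic near $\Sigma_\alpha$. For $\alpha_4$ we use $w'\Phi_{\alpha_1}w^{-1}$.

\subsection{Two parallel axes}

\begin{lemma}\label{lem:pair}
Let $\alpha,\beta$ be parallel axes. Any two curves $C_{\alpha,P}$ and $C_{\beta,Q}$ meet in exactly two points, counted with multiplicity. If $\Phi_\alpha=\Phi_\beta$ on a non-empty open subset of $\G_\alpha\cap\G_\beta$, then they agree on all of $\G_\alpha\cap\G_\beta$ and near $\Sigma_\alpha\cap\Sigma_\beta$.
\end{lemma}

\begin{proof}
Let $P,Q$ be bounded. Non-real common points lie over the compact set $A_{\alpha,P}\cap A_{\beta,Q}$. Real ones are geodesics that pass within a bounded distance of both axes, and so lie in a compact subset of $\G$. All intersections thus take place in fixed compact pieces of the curves, and their total multiplicity does not depend on $(P,Q)$.

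Very thin bands around $\alpha$ and $\beta$ have disjoint convex sets. Their common tangents are close to the geodesic from $\alpha^-$ to $\beta^+$ or to the one from $\beta^-$ to $\alpha^+$. Near each of these, $(I_\alpha,I_\beta)$ are coordinates, so there is one transverse intersection. This proves the first assertion.

Increase $P$ until the two convex sets first touch. Their common tangent at that point belongs to both curves. The curves are tangent there, since both tangent Jacobi fields vanish at the point of contact. So for these parameters there is just one common point.

Take any compact rectangle of parameters $(P,Q)$ that contains this pair and the parameters of a point of the given open set. Let $\mathcal X$ be the set of solutions of
\[
\Psi_\alpha(\zeta_1,P)=\Psi_\beta(\zeta_2,Q),
\]
with $(P,Q)$ in a thin connected complex neighborhood of the rectangle. Here $\zeta_1,\zeta_2$ are taken modulo the imaginary periods and lie in the pieces above. Since $\Psi_\alpha$ and $\Psi_\beta$ are local biholomorphisms, $\mathcal X$ is a complex manifold. It maps properly, with degree two, onto the neighborhood. One fiber is a single point, so $\mathcal X$ is connected.

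The identity $\Psi'_\alpha(\zeta_1,P)=\Psi'_\beta(\zeta_2,Q)$ holds on an open set of real points of $\mathcal X$. It therefore holds on all of $\mathcal X$, which proves the second assertion.
\end{proof}

\subsection{Covering the space of geodesics}

Fix $i$, and let $\alpha,\beta$ be the axes $\alpha_i,\alpha_{i+1}$, oriented so as to be opposed. Let $\gamma=a_i^k\beta$, where $k$ is so large that $\alpha,\beta,\gamma$ bound half-planes with disjoint closures, both in $M$ and in $M'$. The three axes are then pairwise opposed. Define $\Phi_\gamma$ and $\Phi_{\bar\gamma}$ by transporting $\Phi_\beta$ and $\Phi_{\bar\beta}$ with $a_i^k$ and $a_i'^{\,k}$.

\begin{proposition}\label{prop:global}
The six maps attached to $\alpha,\beta,\gamma$ and their reverses are restrictions of one analytic area preserving diffeomorphism $\Phi:\G\to\G'$, which commutes with $\iota$.
\end{proposition}

\begin{proof}
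For an oriented axis $\nu$ put $\Phi^\iota_\nu=\iota\Phi_{\bar\nu}\iota$. This is again a map of the form $\Psi'\circ\Psi^{-1}$ for $\nu$. By Lemmas~\ref{lem:lengths} and~\ref{lem:pair}, we have $\Phi_\alpha=\Phi_{\bar\beta}$ and $\Phi^\iota_\alpha=\Phi^\iota_{\bar\beta}$ on $\G_\alpha\cap\G_{\bar\beta}$. Near the geodesic from $\alpha^-$ to $\bar\beta^+$, both maps therefore preserve the coordinates $(I_\alpha,I_{\bar\beta})$ and send this geodesic to its counterpart. So they coincide there. By analyticity of the parametrizations, $\Phi_\nu^\iota=\Phi_\nu$ for all six axes.

For the opposed pair $\alpha,\beta$, a geodesic of $\G_\alpha\cap\G_\beta$ has both endpoints in one of the two ideal intervals between the axes. So this set has two components. The geodesic from $\alpha^-$ to $\beta^+$ lies in the closure of one, and $\Phi_\alpha=\Phi_\beta$ near it by Lemma~\ref{lem:lengths}. The geodesic from $\beta^-$ to $\alpha^+$ lies in the closure of the other. Near it the same equality follows by applying $\iota$ to the pair $\bar\alpha,\bar\beta$. Hence the maps attached to $\alpha$ and $\beta$, with any orientations, agree on their overlaps. By equivariance the same is true of $\alpha$ and $\gamma$.

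Now orient $\beta$ and $\gamma$ in any way. Each component of their overlap contains an open set of geodesics apart from $\alpha$. On this set both maps equal $\Phi_\alpha$ or $\Phi_{\bar\alpha}$. So they agree on the overlap too.

A geodesic has only two endpoints, so it is apart from one of $\alpha,\beta,\gamma$. The six maps thus define $\Phi$ on all of $\G$. Exchanging $M$ and $M'$ gives its inverse.
\end{proof}

\section{Recovering points}

In the cyclic sequence
\begin{equation}\label{eq:six}
\alpha,\ \bar\beta,\ \gamma,\ \bar\alpha,\ \beta,\ \bar\gamma
\end{equation}
consecutive axes are parallel. We first study one consecutive pair, which we call $\nu,\kappa$. Subscripts show to which axis the coordinate $z$ and its imaginary part $y$ belong.

\subsection{The sector between two hypersurfaces}\label{sec:sector}

\begin{lemma}\label{lem:vertex}
The part of $\Sigma_\nu$ over a compact subset of $M$ is mapped by $\Phi_\nu$ to a set lying over a compact subset of $M'$. On this part, $|\mu'\circ\Phi_\nu|\le C|\mu|$.
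\end{lemma}

\begin{proof}
By Lemma~\ref{lem:wide}, corresponding axes have the same $\ell_0$, and it suffices to show that $s_P-s_P'$ is bounded. Choose $Q$ with $Q/\ell_{0,\kappa}=P/\ell_{0,\nu}$. By the same lemma, the ratio of the sections $\mu_{\kappa,Q}$ and $\mu_{\nu,P}$ tends to the non-constant holomorphic function $dz_\nu/dz_\kappa$. This function equals 1 at the midpoint of the hyperbolic common perpendicular of the lines $y_\nu=0$ and $y_\kappa=0$.

So for large $P$, the curves $C_{\nu,P}$ and $C_{\kappa,Q}$ meet over a point near that midpoint. By Lemma~\ref{lem:pair} and conjugation, this is their only common point with $\psi>0$. The same holds in $M'$, and $\Phi_\nu$ takes one common point to the other. Thus a single value of $\zeta$ has foot points in fixed compact subsets of both surfaces. This bounds $s_P-s'_P$.
\end{proof}

\begin{lemma}\label{lem:nocross}
If $x$ is within distance 1 of $\nu$ and far enough from $\kappa$, then $\Sigma_\nu$ and $\Sigma_\kappa$ are disjoint over $x$.
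\end{lemma}

\begin{proof}
Suppose that $\mu_{\nu,P}(x)=\mu_{\kappa,Q}(x)$. Lemma~\ref{lem:round} gives $P\asymp e^\psi\asymp Q\cos y_\kappa(x)$, so $Q/P$ is large.

Fix a hyperbolic ray from a point of $\nu$ to an ideal point on the side of $\nu$ away from $\kappa$. Along it, $\cos y_\kappa\asymp\cos y_\nu$. It crosses the caustic of $A_{\nu,P}$ on that side at a point where $P\cos y_\nu\ge c$. There $Q\cos y_\kappa$ is large, so this point is interior to $A_{\kappa,Q}$.

All tangents of this caustic lie in $\G_\kappa$. The tangent at the crossing point enters the interior of $A_{\kappa,Q}$, whereas tangents far along the caustic in either direction miss $A_{\kappa,Q}$. So two of them are tangent to it. With the point over $x$ and its conjugate, this gives four common points of the two curves, contradicting Lemma~\ref{lem:pair}.
\end{proof}

Let $\Theta:M\to\R$ be a continuous choice of the angle from $e_\nu$ to $e_\kappa$. Since $\bar\nu\notin\G_\kappa$, we can normalize it so that $|\Theta|<\pi$ along $\nu$. The geodesic $\nu$ is tangent to one caustic of $\kappa$. It enters the sets $A_{\kappa,Q}$ before that point and leaves them afterwards. So $\Theta$ has opposite signs near the two ends of $\nu$.

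In the fiber over $x$, consider the loop that runs out along $R_\nu(x)$, follows the unit circle through the angle $\Theta(x)$, and returns along $R_\kappa(x)$. Its winding number defines an integer valued function $\chi$ on $Z$, away from $Z_0\cup\Sigma_\nu\cup\Sigma_\kappa$. As currents on $Z\setminus Z_0$,
\begin{equation}\label{eq:jump}
d\chi=[\Sigma_\nu]-[\Sigma_\kappa],
\end{equation}
where the orientation of each hypersurface depends only on its own axis. Put $\chi^\pm=\max(\pm\chi,0)$. Near points far along $\nu$, the loop is a Jordan curve by Lemma~\ref{lem:nocross}, oriented according to the sign of $\Theta$. We conclude:
\begin{equation}\label{eq:vanish}
\text{each of $\chi^+$ and $\chi^-$ vanishes identically over some open subset of $M$.}
\end{equation}

Finally, add the six loops belonging to \eqref{eq:six}. The arcs $R$ cancel. The first three angles lead from $e_\alpha$ to $-e_\alpha$, and the last three are equal to them. Hence
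\begin{equation}\label{eq:odd}
\text{the sum of the six functions $\chi$ is an odd constant.}
\end{equation}

\subsection{Filling in the fibers}

\begin{proposition}\label{prop:points}
For every $x_0\in M$ there is a point $x_0'\in M'$ with $\Phi(U_{x_0})=U_{x_0'}$.
\end{proposition}

\begin{proof}
Choose an open disk $O\subset M$ that contains $x_0$ and meets the twelve open sets of \eqref{eq:vanish}. Choose a closed disk $O'\subset M'$ that meets all geodesics of $\Phi(U_x)$ for $x\in\bar O$. By Lemma~\ref{lem:vertex} we may assume that the six sets $\Phi_\nu(\Sigma_\nu|_{\bar O})$ lie over $O'$. Let $\K'\subset W'$ be the image of the closed unit disk bundle over $O'$. By Lemma~\ref{lem:stein}, $Z|_O$ is Stein and $\K'$ has a Stein neighborhood $\mathcal D$.

{\it Extending functions.} Let $h'$ be holomorphic on $\mathcal D$ and vanish on the zero section. As $\Phi$ is analytic, $h=h'\circ\Phi$ is holomorphic on a collar $\{0<\psi<\delta\}$ over $O$, and analytic up to $\psi=0$.

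For a consecutive pair $\nu,\kappa$, extend $h$ by $h'\circ\Phi_\nu$ near $\Sigma_\nu$ and by $h'\circ\Phi_\kappa$ near $\Sigma_\kappa$. These two agree near the intersection by Lemma~\ref{lem:pair}. They also agree with $h'\circ\Phi$ in the collar if $\delta$ is small. Indeed, the real limit points of $\Sigma_\nu$ over $\bar O$ lie in $\G_\nu\cup\{\nu\}$, and $\Phi_\nu=\Phi$ near all of these by analyticity.

Consider the currents $h\,\db\chi^\pm$ on $Z|_O\setminus Z_0$. They are $\db$-closed, since $h$ is holomorphic near their supports. By \eqref{eq:jump} they are dominated by $|h|$ times the volume on $\Sigma_\nu\cup\Sigma_\kappa$. In $\{|\mu|<\varepsilon\}$ we have $|h|=O(\varepsilon)$ by Lemma~\ref{lem:vertex}, and the hypersurfaces have volume $O(\varepsilon)$ by Lemma~\ref{lem:wide}. So the currents have mass $O(\varepsilon^2)$ there. A cutoff function with gradient $O(1/\varepsilon)$ shows that they remain closed across $Z_0$. Since $Z|_O$ is Stein, there are distributions $V^\pm$ on it with
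\[
\db V^\pm=h\,\db\chi^\pm .
\]

On the collar, $V^\pm-h\chi^\pm$ is holomorphic. Expand it in a Laurent series in $\mu$ on each fiber. The coefficients are real-analytic functions on $O$. Over the open set where $\chi^\pm$ vanishes, the function equals $V^\pm$, which is holomorphic on the entire fibers. So the coefficients of the negative powers vanish on this set, and hence on all of $O$.

Now sum over the six pairs. By \eqref{eq:jump}, $\sum(V^+-V^-)$ is holomorphic on $Z|_O$. So $h\sum\chi$ has no negative powers either. By \eqref{eq:odd}, neither has $h$. Thus $h'\circ\Phi$ extends holomorphically from the circle $U_{x_0}$ to the unit disk.

The same holds for every holomorphic function $h_1$ on $\mathcal D$. To see this, choose $h'$ as above, not identically zero on $\Phi(U_{x_0})$. All the products $(h_1^kh')\circ\Phi$ extend. So $h_1\circ\Phi$ is meromorphic in the disk, and the poles of all its powers have bounded order. It therefore has no poles.

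Embed $\mathcal D$ as a closed submanifold of some $\C^k$. We obtain a holomorphic map $\Delta$ from the closed unit disk to $\mathcal D$ that extends $\Phi|_{U_{x_0}}$. By the maximum principle for the function $\rho$ of Lemma~\ref{lem:stein}, its image lies in $\K'$.

{\it The disk is a fiber.} By reflection, $\Delta$ extends to a holomorphic map of the Riemann sphere into $W'$. Its intersection number with $D_{x'}$ does not depend on $x'$. We compute it for a point $x'$ on a circle concentric with $O'$ and outside it. All intersections are then real.

As $\Delta$ takes the disk into $\K'$, Lemma~\ref{lem:blow} shows that each Jacobi field tangent to $\Phi(U_{x_0})$ vanishes at a point of $O'$. It does not vanish on the larger circle. So the point where a geodesic of this loop leaves the circle is a locally invertible function of the geodesic. This function has degree $\pm1$, because $\Phi$ is a homeomorphism of annuli. The same holds for the point of entry. There are thus two transverse intersections, and the intersection number is 2.

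Since $\Phi$ commutes with $\iota$, we have $\Delta(-\mu)=\iota\Delta(\mu)$. So $\Delta(0)$ lies on the zero section, over some point $x_0'$. Moreover, going half way around the loop $\Phi(U_{x_0})$ reverses a geodesic and exchanges its two sides, so some geodesic of the loop passes through $x_0'$. The sphere therefore meets $D_{x_0'}$ at $\mu=0$, at $\mu=\infty$, and on the unit circle. As the intersection number is 2, it is contained in $D_{x_0'}$. Hence $\Phi(U_{x_0})=U_{x_0'}$.
\end{proof}

\subsection{Finalizing the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:points}, applied to $\Phi$ and its inverse, gives a bijection $F:M\to M'$ with $\Phi(U_x)=U_{F(x)}$. The relatively compact components of $\G\setminus(U_{x_1}\cup U_{x_2})$ consist of the geodesics separating $x_1$ from $x_2$. By Crofton's formula their total area is $4\operatorname{dist}(x_1,x_2)$. Since $\Phi$ preserves area, $F$ is an isometry.

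The maps $\Phi$ obtained for $i=1,2,3$ are analytic. The first two agree on $\G_{\alpha_2}$ and the last two on $\G_{\alpha_3}$, so they are all equal. The identities $\Phi a_i=a_i'\Phi$ and $\Phi w=w'\Phi$ hold on $\G_{\alpha_i}$ and $\G_{\alpha_1}$ respectively, and hence everywhere. So they hold for $F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:group}]
Both actions are non-elementary and Fuchsian for the conformal hyperbolic metrics. Choose non-commuting hyperbolic elements $c,d\in\Gamma$. After replacing $d$ by $d^kcd^{-k}$ with $k$ large, their axes are apart in both surfaces. Put $a_i=c^{ij}dc^{-ij}$ for $i=1,2,3$. Let $H_i$ be the half-plane bounded by the axis of $a_i$ that does not contain the axis of $c$. For large $j$ the $H_i$ have disjoint closures, ideal points included, in both surfaces. They all lie on the same side of their oriented boundaries, and we orient $M'$ so that this side is the same as in $M$.

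Let $h\in\Gamma$. Then $h\alpha_2^+\ne\alpha_1^-$, for otherwise discreteness would force $hc^j$ to reverse $\alpha_1$ and so to have a fixed point. Therefore, for $w=a_1^kha_2^k$ with $k$ large, the half-plane $wH_1$ is close to $\alpha_1^+$. Its closure misses that of $H_3$, in both surfaces. By Theorem~\ref{thm:main}, an isometry intertwines the actions of $a_1,a_2,w$, and so also those of $h$. It does not depend on $h$, since only the identity commutes with both $a_1$ and $a_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
Orient $S$ and $S'$ compatibly with $Y$. Choose three disjoint curves that cut $Y$ into a cycle of three pairs of pants, and a simple closed curve $w$ that crosses each of them once. Joining the three curves to the base point along $w$ gives hyperbolic elements $a_1,a_2,a_3$. Together with $w$ they generate $\pi_1(Y)$.

The axes $\alpha_1,\dots,\alpha_4$ are the lifts crossed in succession by a lift of $w$. They are apart, and their positions depend only on the topology. The word $a_1^{n_1}a_2^{n_2}a_3^{n_3}w$ represents the image of $w$ under Dehn twists along the three curves, so it is simple. Theorem~\ref{thm:main} applies.
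\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:closed}]
The two surfaces have the same universal cover $M$, so it suffices to show that the isometry group of $M$ is discrete. If it had dimension at least 2, it would have an open orbit, and the curvature would be constant by analyticity. If it had dimension 1, its Killing field would have zero derivative of $K$ along it and would be preserved up to a scalar by $\pi_1(S)$. The commutator subgroup would then commute with its flow. That flow would fix the endpoints of all axes of this non-elementary subgroup, and so would be trivial.
\end{proof}

\appendix
\section{Stein neighborhoods}

We use Narasimhan's theorem \cite{Na} that a complex manifold with a continuous strictly plurisubharmonic exhaustion is Stein. The other properties of Stein manifolds used in this article are standard; see \cite{Ho}.

\begin{lemma}\label{lem:stein}
Let $O\subset M$ be an open metric disk and $\K\subset W$ the image of the closed unit disk bundle over $\bar O$. Near $\K$ there is a continuous plurisubharmonic function $\rho\ge0$ with zero set $\K$. For small $\varepsilon$ the set $\{\rho<\varepsilon\}$ is Stein, and so is $Z|_O$.
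\end{lemma}

\begin{proof}
Let $\tau$ be arc length on $\partial O$, counterclockwise. The boundary of $\K$ lies in the union of the curves $D_\tau$. Near a non-real boundary point, this union is an analytic hypersurface and $\tau$ is constant on its complex leaves. So $\tau$ extends holomorphically. Comparing orientations shows that locally $\K=\{\im\tau\ge0\}$.

A real point of $\K$ is a geodesic that meets $\partial O$ in two points, counted with multiplicity. Complexifying the equation of incidence gives two roots $\tau_1,\tau_2$ for each nearby point of $W$. They identify a neighborhood with a product of two disks or, at a tangent geodesic, with the symmetric square of a disk. A root $\tau_j$ is real exactly when the point lies on the corresponding curve $D_{\tau_j}$.

Each of the regions given by the signs of $\im\tau_1,\im\tau_2$ is thus inside $\K$ or disjoint from it. A region with a negative sign is adjacent, from the side $\im\tau_j<0$, to a non-real point of some $D_{\tau_j}$. This point is either outside $\K$ or of the kind treated first. In both cases the region is not in $\K$. Since $\K$ is the closure of its interior, locally $\K=\{\im\tau_1\ge0,\ \im\tau_2\ge0\}$.

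Near $\partial\K$ let $\rho$ be the maximum of $0$ and the one or two functions $-\im\tau_j$, and let $\rho=0$ in the interior of $\K$. These definitions give the same germ at each point of $\K$, so they define $\rho$ on a neighborhood.

We next find a strictly plurisubharmonic function near $\K$. By \eqref{eq:levi},
\[
dd^c|\mu|^2=e^{-2\psi}\,(4\,\omega\wedge d\psi-2K\,\eta_1\wedge\eta_2),
\]
which is positive definite on $Z\setminus Z_0$. Along $Z_0$ it is non-negative, with kernel $TZ_0$. Add to $|\mu|^2-1$ a small multiple of $|z|^2$, cut off outside a neighborhood of $Z_0$. The resulting function $\varphi_1$ is strictly plurisubharmonic near the non-real points of $\K$.

For the real points, let $\tilde\tau_1,\tilde\tau_2$ be the coordinates given by a larger circle. On $\K$ we have $\im\tilde\tau_1\asymp\psi$ for small $\psi$. For large $C$ and small $\delta$, the strictly plurisubharmonic function
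\[
\varphi_2=\tfrac\delta2-C\im\tilde\tau_1+(\im\tilde\tau_1)^2+(\im\tilde\tau_2)^2
\]
exceeds $\varphi_1$ on $\K$ near $\psi=0$, and is less than $\varphi_1$ at $\psi=\delta$. Let $\varphi$ be $\varphi_2$ near the real points, $\max(\varphi_1,\varphi_2)$ for $0<\psi<\delta$, and $\varphi_1$ beyond.

Then $\varphi-\log(\varepsilon-\rho)$ is a strictly plurisubharmonic exhaustion of $\{\rho<\varepsilon\}$. Finally, $Z|_O$ is the interior of the intersection of these Stein domains, so it is Stein.
\end{proof}

\section{Deforming an elliptic curve}

The following argument is the one McLean \cite{McLean} uses for special Lagrangian submanifolds.

\begin{lemma}\label{lem:elliptic}
Let $C$ be a smooth elliptic curve in a complex surface with a holomorphic symplectic form $\Omega$, and let $c$ be a non-trivial simple loop on $C$. Near $C$ there is a holomorphic submersion $P$, with compact fibers among which is $C$, such that $\Omega=dP\wedge d\zeta$. Here $d\zeta$ is the holomorphic differential on the fibers with period 1 along $c$. The function $P$ is unique up to a constant.
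\end{lemma}

\begin{proof}
Contraction with $\Omega$ identifies the normal bundle of $C$ with its cotangent bundle, which $d\zeta$ trivializes. Using a smooth tubular neighborhood, we describe nearby tori as graphs of functions $f:C\to\C$. A real surface is a complex curve exactly when $\Omega$ vanishes on it.

Pulling back $\Omega$ to the graph defines a smooth map from $C^{1,1/2}$ functions to $C^{0,1/2}$ two-forms of integral zero. Its derivative at $0$ is $f\mapsto\db f\wedge d\zeta$. This is onto, and its kernel consists of the constants. By the implicit function theorem, a neighborhood of $C$ is smoothly foliated by elliptic curves.

On each leaf, let $P$ be the integral of $\Omega$ over a cylinder swept out by $c$ from $C$ to that leaf. If $X$ is a variation field of the leaves, the restriction of $\Omega(X,\cdot)$ to a leaf is a closed $(1,0)$-form with period $dP(X)$ along $c$. So it equals $dP(X)\,d\zeta$. Hence $dP=\Omega(\cdot,\partial_\zeta)$, which is complex linear and non-zero. Uniqueness holds because a holomorphic function is constant on every connected compact curve.
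\end{proof}

\end{document}
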